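\documentclass[12pt]{article}

\usepackage[english]{babel}
\usepackage{amsmath,amssymb,hyperref,latexsym}

\newcommand{\E}{\mathbb{E}}
\newcommand{\mathd}{\mathrm{d}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\sq}{\mathfrak{s}}
\newenvironment{proof}{\noindent\textbf{Proof\ }}{\hspace*{\fill}$\Box$\medskip}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\begin{document}

\title{The Hilbert transform and the UMD constant in Banach lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  We determine the optimal relation between the $L^p$ norm of the Hilbert transform and the UMD constant for functions with values in a Banach lattice. If $t$ is one of these two numbers, then the other is at most an absolute multiple of $t\sqrt{\log (2t)}$. This replaces the quadratic bounds of Burkholder and Bourgain. We construct lattices that attain the new bound in each of the two directions.
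\end{abstract}

\section{Introduction}

The dyadic shift $\mathcal{S}_0 : h_{I_{\pm}} \mapsto \pm h_{I_{\mp}}$ of Domelevo and Petermichl has the same norm as the Hilbert transform, up to absolute constants, for every Banach space of values \cite{DP1}. Its slices form the dyadic Riesz vector, whose norm is controlled linearly by that of the continuous Riesz vector \cite{DP2}. These models give a dyadic form to an older problem. Write $\hbar$ for the norm of the Hilbert transform on $L^p_X$ and $\beta$ for the UMD constant of $X$. Burkholder \cite{Bur83} and Bourgain \cite{Bou83} proved
\[ \hbar \lesssim \beta^2, \qquad \beta \lesssim \hbar^2 . \]
Whether the squares can be removed became known as the UMD conjecture, see \cite{Bur01,DP1}. Linear bounds in terms of $\beta$ were found for even operators by Geiss--Montgomery-Smith--Saksman \cite{GMS} and Pott--Stoica \cite{PS}. But Lorist and van Neerven \cite{LvN} have recently shown that both quadratic estimates are sharp in the class of all Banach spaces.

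Here we solve the problem for Banach lattices. This class contains the Lebesgue, Lorentz and Orlicz spaces, all their iterates, and every space with a $1$-unconditional basis. To our knowledge, no estimate better than the quadratic one was available for it. The answer turns out to be neither linear nor quadratic:
\[ \hbar \lesssim \beta \sqrt{\log (2\beta)}, \qquad \beta \lesssim \hbar \sqrt{\log (2\hbar)}, \]
and both estimates are optimal. So in lattices the UMD conjecture fails, and it fails by exactly the square root of a logarithm.

Let us describe the proof of the upper bound. Each of $\beta$ and $\hbar$ controls linearly the square function, both in $X$ and in $X^*$. Using the two square functions at once gives the quadratic estimate, as in Garling \cite{Gar}. We use only one of them at each dyadic interval. A weight with $A_2$ characteristic $K$ is shown to split the tree into two parts. On the first part the weight behaves as if its $A_\infty$ characteristic were $\log K$, and on the second part its inverse does. This yields a weighted inequality in which $K$ appears only through $\sqrt{\log K}$. A polynomial bound for the lattice maximal operator and the algorithm of Rubio de Francia \cite{RdF} then suffice.

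The examples start from a matrix of size $4^L$ on which martingale transforms and the Hilbert transform differ by a factor $\sqrt{L}$. This is an operator form of the phenomenon discovered in \cite{LvN}, and it is related to the summation operators studied by Wenzel \cite{Wen}. We claim no novelty for this step, Lemma \ref{lmkernel}, but we prove it because the size of the matrix matters. The difference comes from cancellation, and in a lattice one can destroy cancellation by multiplying with arbitrary signs. Our main task is to make these signs useless. We chain $4^L$ copies of the matrix in a Riesz product. The signs then give rise to a bounded martingale, whose quadratic variation has to be shared among all the copies. Repeating a logarithmic gain over exponentially many generations is an idea we take from the weights of Reguera and Thiele \cite{RT}. The last step turns an operator into a single space; compare Geiss \cite{Gei} for an earlier passage of this kind.

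\section{Main results}

All spaces are real and nonzero, and $\lesssim$ and $\simeq$ refer to absolute constants. Let $r_1,r_2,\ldots$ be the Rademacher functions on $[0,1)$. A step function is a function of finitely many of them, and $f=\E f+\sum_n \mathd f_n$ is its martingale expansion. For $1<p<\infty$, let $\beta_p(X)$ be the supremum of the norms of the maps $f\mapsto\sum_n\pm\mathd f_n$ on $L^p_X$. This is the usual UMD constant. Let $\hbar_p(X)$ be the norm of the Hilbert transform on $L^p_X$, which is the same on the line and on the circle. See \cite{HNVW} for these facts.

\begin{theorem}
  \label{th1}There is an absolute constant $C$ such that for every UMD Banach lattice $X$ and every $1<p<\infty$
  \[ \hbar_p(X)\leqslant C\beta_p(X)\sqrt{\log(2\beta_p(X))},\qquad
     \beta_p(X)\leqslant C\hbar_p(X)\sqrt{\log(2\hbar_p(X))}. \]
\end{theorem}

\begin{theorem}
  \label{th2}For every integer $L\geqslant1$ there are finite dimensional Banach lattices $X^-_L$ and $X^+_L$ with
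  \[ \beta_2(X^-_L)\simeq\hbar_2(X^+_L)\simeq16^L\sqrt{L},\qquad
     \hbar_2(X^-_L)\simeq\beta_2(X^+_L)\simeq16^L L . \]
\end{theorem}

Replacing $2$ by $p$ changes $\beta$ and $\hbar$ by factors bounded above and below in terms of $p$ alone. Hence both estimates in Theorem \ref{th1} are sharp for every $p$.

\section{The upper bound strategy}

This section contains the proof of Theorem \ref{th1}.

\subsection{The dyadic models}

Group the signs in pairs by setting $\varepsilon_n=r_{2n-1}r_{2n}$ and $\varepsilon'_n=r_{2n}$. These are again independent signs, and every step function has an expansion
\[ f=\E f+\sum_n(\alpha_n\varepsilon_n+\alpha'_n\varepsilon'_n+\alpha''_n\varepsilon_n\varepsilon'_n) \]
whose $n$th coefficients depend on the first $n-1$ pairs. Define
\[ T_+f=\sum_n\alpha_n\varepsilon_n,\qquad T_-f=\sum_n(\alpha_n\varepsilon'_n-\alpha'_n\varepsilon_n). \]
The operator $T_+$ is symmetric and $T_-$ is antisymmetric. On $L^p_X$,
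\begin{equation}
  \|T_+\|\leqslant\beta_p(X),\qquad\|T_-\|\simeq\hbar_p(X).\label{models}
\end{equation}
Indeed, $T_+$ is a martingale transform with coefficients $0$ and $1$, while $T_-$ is the dyadic Riesz transform $\mathcal{S}_2$ of \cite{DP2} in dimension two. By \cite[Theorem 1]{DP2}, its norm is at most an absolute multiple of that of the planar Riesz vector. The method of rotations then gives $\|T_-\|\lesssim\hbar_p(X)$. Conversely, $\hbar_p(X)\lesssim\|\mathcal{S}_0\|$ by \cite{DP1}. Also $\mathcal{S}_0=\mathcal{S}_1+\mathcal{S}_2$, where $\mathcal{S}_1$ is a rescaled copy of $\mathcal{S}_2$ on each half of $[0,1)$.

A UMD lattice is reflexive, hence order complete. By Freudenthal's theorem, any finitely many of its vectors can be approximated from a finite dimensional sublattice. So in this section we may take $X$ to be $\mathbb{R}^d$ with a lattice norm. Moduli, products and suprema are understood coordinatewise.

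Let $\sq\geqslant1$ be the least constant for which
\[ \Big\|\Big(\sum_n|\mathd f_n|^2\Big)^{1/2}\Big\|\leqslant\sq\|f\| \]
holds for step functions both in $L^p_X$ and in $L^{p'}_{X^*}$. Then
\begin{equation}
  \sq\lesssim\min\{\beta_p(X),\hbar_p(X)\}.\label{smin}
\end{equation}
For $\beta_p$, apply the $L^1$ Khintchine inequality in each coordinate to a transform with random signs. For $\hbar_p$, realize $f$ as a function of the $\varepsilon_n$ alone, and apply the same inequality in the variables $\varepsilon'_n$ to $T_-f=\sum_n\alpha_n\varepsilon'_n$. The dual space is covered because $\beta_{p'}(X^*)=\beta_p(X)$ and $\hbar_{p'}(X^*)=\hbar_p(X)$.

Any one of $\varepsilon_n$, $\varepsilon'_n$, $\varepsilon_n\varepsilon'_n$ may be regarded as the first toss of the $n$th pair. Therefore, in both spaces,
\begin{equation}
  \|Sf\|\leqslant3\sq\|f\|,\qquad\text{where }Sf=\Big(\sum_n|\alpha_n|^2+|\alpha'_n|^2+|\alpha''_n|^2\Big)^{1/2}.\label{Sbound}
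\end{equation}

\subsection{Preliminary key lemmata}

Let $M$ be the dyadic maximal operator, acting in each coordinate. Let $\mu<\infty$ be the larger of its norms on step functions in $L^p_X$ and in $L^{p'}_{X^*}$. For a step function $h>0$ in either space, the step function $\mathcal{R}h=\sum_{i\geqslant0}(2\mu)^{-i}M^ih$ satisfies
\[ h\leqslant\mathcal{R}h,\qquad\|\mathcal{R}h\|\leqslant2\|h\|,\qquad M\mathcal{R}h\leqslant2\mu\mathcal{R}h. \]
Boundedness of $M$ in UMD lattices is due to Bourgain \cite{Bou84} and Rubio de Francia \cite{RdF}, and a quadratic bound to Kalton--Lorist--Weis \cite{KLW}. We prove the version we need. Averages are denoted by $\langle f\rangle_P$, and $f(P)=\int_Pf$.

\begin{lemma}
  \label{lmmax}We have $\mu\lesssim\sq^2$.
\end{lemma}

\begin{proof}
  Let $h>0$ and $f=\mathcal{R}h$. The following construction is made in each coordinate separately. The principal intervals are $[0,1)$ and, recursively, the maximal dyadic $P'$ in a principal $P$ with $\langle f\rangle_{P'}>2\langle f\rangle_P$. These $P'$ cover at most half of $P$. Thus, with all intervals principal,
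  \[ Mf\leqslant2\max_P\langle f\rangle_P\chi_P,\qquad\sum_{P'\subset P}f(P')\leqslant2\int_PMf\leqslant4\mu f(P). \]
  Let $m=\lceil8\mu\rceil$, and obtain $E_P$ by removing from $P$ its principal descendants of generation $m$. The masses of successive generations decrease, so $f(E_P)\geqslant f(P)/2$. Let $A_n$ be the union of the $E_P$ with $|P|=2^{-n}$. No point lies in more than $m$ of the sets $A_n$.

  Take new independent signs $\delta_n$ and put $f'=f\sign(\sum_n\delta_n\chi_{A_n})$. Symmetry and Khintchine's inequality give
  \[ \E_\delta[\delta_nf']\geqslant(2m)^{-1/2}f\chi_{A_n}. \]
  Expand $f'$ in the order $\delta_0,r_1,\delta_1,r_2,\ldots$ On a principal $P$ of length $2^{-n}$, the modulus of the difference at the toss $\delta_n$ then has $\delta$-average at least $\frac12(2m)^{-1/2}\langle f\rangle_P$. Hence
  \[ Mh\leqslant Mf\leqslant4\sqrt{2m}\,\E_\delta\Big(\sum_n|\mathd f'_n|^2\Big)^{1/2}. \]
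  Since $|f'|\leqslant f$, taking norms yields $\mu\lesssim\sq\sqrt{\mu}$.
\end{proof}

The next two lemmata concern scalar functions. Let $\mathcal{Q}$ be the tree of dyadic intervals of length $4^{-n}$, $n\geqslant0$, so that each $Q\in\mathcal{Q}$ has four children $Q'$. Put
\[ d_Qf=\Big(\sum_{Q'}|Q'|\,(\langle f\rangle_{Q'}-\langle f\rangle_Q)^2\Big)^{1/2}. \]
Then $\|Sf\|^2_{L^2(v)}=\sum_Q(d_Qf)^2\langle v\rangle_Q$ for every weight $v$.

\begin{lemma}
  \label{lmsplit}Let $v>0$ be a step function, let $u=1/v$, and assume $\langle u\rangle_Q\langle v\rangle_Q\leqslant K$ for all $Q\in\mathcal{Q}$. There is a partition $\mathcal{Q}=\mathcal{Q}_u\cup\mathcal{Q}_v$ such that for $w\in\{u,v\}$ and all $R\in\mathcal{Q}$
  \[ \sum_{Q\in\mathcal{Q}_w,\,Q\subset R}\frac{(d_Qw)^2}{\langle w\rangle_Q}\lesssim\log(2K)\,w(R). \]
\end{lemma}

\begin{proof}
  Declare $[0,1)$ a stopping interval, of either type. The stopping children of a stopping interval $P$ are the maximal $P'\subset P$ in $\mathcal{Q}$ for which
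  \[ \langle v\rangle_{P'}<\frac{\langle v\rangle_P}{8K}\quad(\text{type }v)\qquad\text{or}\qquad\langle u\rangle_{P'}<\frac{\langle u\rangle_P}{8K}\quad(\text{type }u). \]
  The cases exclude each other, because $1\leqslant\langle u\rangle_Q\langle v\rangle_Q\leqslant K$ for all $Q$. Let $\mathcal{T}(P)$ consist of the $Q$ for which $P$ is the smallest stopping interval containing $Q$. Let $\mathcal{Q}_w$ be the union of the $\mathcal{T}(P)$ with $P$ of type $w$. By symmetry we only treat $w=v$.

  We first estimate one tree. For $Q\in\mathcal{T}(P)$ we have
  \[ (8K)^{-1}\langle v\rangle_P\leqslant\langle v\rangle_Q\leqslant K/\langle u\rangle_Q\leqslant8K^2\langle v\rangle_P. \]
  The children of $Q$ satisfy $\langle v\rangle_{Q'}\leqslant4\langle v\rangle_Q$, and $(x\log x)''\geqslant1/4$ on $(0,4]$. Therefore
  \[ \frac{(d_Qv)^2}{\langle v\rangle_Q}\leqslant8\sum_{Q'}v(Q')\log\frac{\langle v\rangle_{Q'}}{\langle v\rangle_Q}. \]
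  The right hand sides telescope, and for $R\in\mathcal{T}(P)$ we obtain
  \begin{equation}
    \sum_{Q\in\mathcal{T}(P),\,Q\subset R}\frac{(d_Qv)^2}{\langle v\rangle_Q}\leqslant8\log(256K^3)\,v(R).\label{onetree}
  \end{equation}

  Next we count the trees. On a stopping child of type $u$ the average of $v$ has grown by a factor at least $8$, and vice versa. So the stopping children cover at most a quarter of $P$. Also $\langle v\rangle_P\leqslant K/\langle u\rangle_P\leqslant K\langle\sqrt v\rangle_P^2$ by Jensen's inequality. Summing over all stopping intervals in any $R\in\mathcal{Q}$ gives
  \[ \sum_{P\subset R}v(P)\leqslant2K\int M(\sqrt v\chi_R)^2\leqslant8Kv(R). \]
  The stopping children of $P$ of type $v$ have total $v$-mass at most $v(P)/(8K)$. Counting separately the maximal stopping intervals in $R$, we conclude that
  \[ \sum_{P\subset R,\ P\text{ of type }v}v(P)\leqslant2v(R). \]
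  Now apply (\ref{onetree}) to these trees and to the tree containing $R$.
\end{proof}

\begin{lemma}
  \label{lmweighted}Under the same assumptions, all step functions $f,g$ satisfy
  \[ \sum_{Q\in\mathcal{Q}}d_Qf\,d_Qg\lesssim\sqrt{\log(2K)}\,\big(\|Sf\|_{L^2(v)}\|g\|_{L^2(u)}+\|f\|_{L^2(v)}\|Sg\|_{L^2(u)}\big). \]
\end{lemma}

\begin{proof}
  We pass to weighted martingale differences, as in Nazarov--Treil--Volberg \cite{NTV}. Let $\psi=g/v$, with weighted averages $\psi_Q=\langle g\rangle_Q/\langle v\rangle_Q$. From
  \[ \langle g\rangle_{Q'}-\langle g\rangle_Q=\langle v\rangle_{Q'}(\psi_{Q'}-\psi_Q)+\psi_Q(\langle v\rangle_{Q'}-\langle v\rangle_Q) \]
  we get
  \[ \frac{(d_Qg)^2}{\langle v\rangle_Q}\leqslant8\sum_{Q'}v(Q')(\psi_{Q'}-\psi_Q)^2+2\psi_Q^2\frac{(d_Qv)^2}{\langle v\rangle_Q}. \]
  Sum over $\mathcal{Q}_v$. The first terms are handled by orthogonality in $L^2(v)$, and the second by Lemma \ref{lmsplit} and the Carleson embedding theorem. This gives
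  \[ \sum_{Q\in\mathcal{Q}_v}\frac{(d_Qg)^2}{\langle v\rangle_Q}\lesssim\log(2K)\|\psi\|^2_{L^2(v)}=\log(2K)\|g\|^2_{L^2(u)}. \]
  By the Cauchy--Schwarz inequality, the sum of $d_Qf\,d_Qg$ over $\mathcal{Q}_v$ is bounded by the first term in the statement. The sum over $\mathcal{Q}_u$ is bounded by the second in the same way.
\end{proof}

\subsection{The proof of Theorem \ref{th1}}

\begin{proof}
  Let $f\in L^p_X$ and $g\in L^{p'}_{X^*}$ be step functions of norm one. Apply $\mathcal{R}$ to $|f|+Sf/\sq$ and to $|g|+Sg/\sq$, after adding small positive constants. By (\ref{Sbound}), the resulting functions $F,G>0$ have norms $\lesssim1$.

  In the $i$th coordinate use the weight $v=G_i/F_i$. Its characteristic satisfies
  \[ \langle u\rangle_Q\langle v\rangle_Q\leqslant\frac{\langle F_i\rangle_Q}{\inf_QG_i}\,\frac{\langle G_i\rangle_Q}{\inf_QF_i}\leqslant4\mu^2\lesssim\sq^4 \]
  by Lemma \ref{lmmax}. Both products of norms in Lemma \ref{lmweighted}, applied to $f_i$ and $g_i$, are at most $\sq\int F_iG_i$. Summing over $i$, we find
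  \[ \sum_i\sum_Qd_Qf_i\,d_Qg_i\lesssim\sq\sqrt{\log(2\sq)}\;\E\langle F,G\rangle\lesssim\sq\sqrt{\log(2\sq)}. \]
  Let $T$ be $T_-$ or a transform $f\mapsto\sum\pm\mathd f_n$. For each $Q\in\mathcal{Q}$, it acts as an $L^2$ contraction on the three dimensional space of martingale differences attached to $Q$. So the left hand side dominates $|\E\langle Tf,g\rangle|$. By (\ref{models}),
  \[ \max\{\beta_p(X),\hbar_p(X)\}\lesssim\sq\sqrt{\log(2\sq)}, \]
  and (\ref{smin}) finishes the proof.
\end{proof}

\section{The lower bound strategy}

We construct both lattices of Theorem \ref{th2} at once. Fix $T\in\{T_+,T_-\}$ and $L\geqslant1$, and put $N=4^L$. The operator $T$ will be large on our lattice, and all transforms of the opposite symmetry will be small.

\subsection{Brownian transforms}

Let $W$ be a planar Brownian motion with its natural filtration. We identify a square integrable variable $f$ with its martingale $f(t)=\E f+\int_0^t\nabla f\cdot\mathd W$. A predictable process $A$ of $2\times2$ matrices of norm at most one is called \emph{admissible} if its values are symmetric when $T=T_-$, and antisymmetric when $T=T_+$. Set
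\[ T_Af=\int_0^\infty A\nabla f\cdot\mathd W. \]
Realizing the $r_n$ as successive unit increments of one coordinate of $W$ shows that every dyadic transform is a restriction of some $T_A$ with $A=\pm I$. Stopping $W$ on the unit circle shows that the Hilbert transform is a restriction of $T_A$ with $A$ a rotation by a right angle. Thus
\begin{equation}
  \sup_{A\text{ admissible}}\|T_A\|_{L^2_X\to L^2_X}\geqslant
  \begin{cases}\beta_2(X)&\text{if }T=T_-,\\ \hbar_2(X)&\text{if }T=T_+.\end{cases}\label{brownian}
\end{equation}

By the strong Markov property, an estimate that holds for all admissible $A$ may be applied conditionally between two stopping times. One consequence is Burkholder's extrapolation. If $Y_0,Y_1$ are two norms on a finite dimensional space and $\E\|T_Af\|_{Y_1}\leqslant B\|f\|_{L^\infty_{Y_0}}$ for all admissible $A$ and all $f$, then
\begin{equation}
  \|T_A\|_{L^2_{Y_0}\to L^2_{Y_1}}\lesssim B.\label{extra}
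\end{equation}
Indeed, start when $\|T_Af\|_{Y_1}$ reaches $\lambda$, and stop when it reaches $2\lambda$ or when $\|f\|_{Y_0}$ has reached $\delta\lambda$. For the maximal functions of the norms this gives
\[ \mathbb{P}\big((T_Af)^*>2\lambda,\ f^*<\delta\lambda\big)\leqslant B\delta\,\mathbb{P}\big((T_Af)^*\geqslant\lambda\big). \]
Take $\delta=1/(8B)$, integrate against $\lambda\,\mathd\lambda$ and use Doob's inequality.

\subsection{Coding}

Let $\mathcal{N}$ be the set of the $N$ outcomes of $(\varepsilon_1,\varepsilon'_1,\ldots,\varepsilon_L,\varepsilon'_L)$, with uniform probability. The operator $T$ acts on functions on $\mathcal{N}$. A \emph{node} is the set of outcomes with a prescribed initial segment. Below, $J$ runs over the nodes of depth $1,\ldots,2L$, and $J'$ is the sibling of $J$. Define
\[ \kappa(J)=\sign\langle T\chi_J,\chi_{J'}\rangle,\qquad k(b,a)=\sum_J\kappa(J)\chi_{J'}(b)\chi_J(a)\quad(a,b\in\mathcal{N}). \]
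At most one term of the sum is nonzero, so $|k|\leqslant1$. The matrix $k$ is symmetric for $T_+$ and antisymmetric for $T_-$.

Let $J$ have depth $2n$, and let $Q$ be its ancestor of depth $2n-2$. Then $\chi_J=x+y$ and $\chi_{J'}=x-y$, where $x=\chi_Q(1\pm\varepsilon_n)/4$ and $y=\pm\varepsilon'_nx$. It follows that
\[ \langle T_+\chi_J,\chi_{J'}\rangle=\|T_+x\|_2^2\geqslant\frac{|J|}4,\qquad|\langle T_-\chi_J,\chi_{J'}\rangle|=2|\langle T_-x,y\rangle|=\frac{|J|}2, \]
where $|J|$ is the probability of $J$. In both cases,
\begin{equation}
  \sum_{b\in\mathcal{N}}\langle Tk(b,\cdot),\chi_{\{b\}}\rangle=\sum_J|\langle T\chi_J,\chi_{J'}\rangle|\geqslant\frac L4.\label{gain}
\end{equation}

Give $\Omega_0=\mathcal{N}\times\{-1,1\}$ the uniform probability. For $a\in\mathcal{N}$ define
\[ \phi_a(b,\varsigma)=1+\tfrac12\varsigma\,k(b,a),\qquad\gamma_a(b,\varsigma)=N\varsigma\,\chi_{\{b=a\}}. \]
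Then $\frac12\leqslant\phi_a\leqslant\frac32$ and
\[ \int\phi_a=\int|\gamma_b|=\int\phi_a|\gamma_b|=1,\qquad\int\phi_a\gamma_b=\tfrac12k(b,a). \]
Let $\Sigma=\{-1,1\}^N$ with counting measure, and $\Omega=\Sigma\times\Omega_0^N$ with the product measure. For distinct $\rho,\sigma\in\Sigma$, let $e(\rho,\sigma)$ be the first index at which they differ. A \emph{label} is a tuple $\ell=(\sigma,a_1,\ldots,a_N)\in\Sigma\times\mathcal{N}^N$. To it we attach two functions on $\Omega$:
\[ f_\ell(\rho,\omega)=\chi_{\{\rho=\sigma\}}\prod_{e=1}^N\phi_{a_e}(\omega_e),\qquad
   g_\ell(\rho,\omega)=\sum_{e=1}^N\chi_{\{\rho\neq\sigma,\ e(\rho,\sigma)=e\}}\gamma_{a_e}(\omega_e). \]
For two labels with $\sigma=\sigma'$ we have $f_\ell\,g_{\ell'}=0$. Otherwise, with $e=e(\sigma,\sigma')$,
\begin{equation}
  \langle f_\ell,|g_{\ell'}|\rangle=1,\qquad\langle f_\ell,g_{\ell'}\rangle=\tfrac12k(a'_e,a_e).\label{pairing}
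\end{equation}
We use two lattice norms on functions on $\Omega$. The unit ball of $Y_0$ is the convex hull of the functions $x$ with $|x|\leqslant f_\ell$ for some $\ell$, and
\[ \|x\|_{Y_1}=\max_\ell\langle|x|,|g_\ell|\rangle. \]

\subsection{Preliminary key lemmata}

Throughout, $A$ is admissible.

\begin{lemma}
  \label{lmkernel}If $m_a\geqslant0$, $a\in\mathcal{N}$, are martingales with $\sum_am_a\leqslant1$, then
  \[ \E\max_{b\in\mathcal{N}}\Big|\sum_ak(b,a)T_Am_a\Big|\lesssim\sqrt L. \]
\end{lemma}

\begin{proof}
  We use the following fact: if $y$ is a martingale with $|y|\leqslant1$ and $h\geqslant0$ is continuous and adapted, then
  \begin{equation}
    \E\int_0^\infty h|\nabla y|^2\mathd t\leqslant\E\sup_th(t).\label{carleson}
  \end{equation}
  To see it, note that after $h$ first exceeds $\lambda$, the remaining quadratic variation of $y$ has conditional mean at most one. Then integrate in $\lambda$.

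  Put $y_b=\sum_ak(b,a)m_a$ and $z_b=T_Ay_b$. We first prove
  \begin{equation}
    \E\sum_bm_bz_b^2\lesssim L.\label{cubic}
  \end{equation}
  By It\^o's formula, the left hand side equals
  \[ \E\int_0^\infty\sum_bm_b|A\nabla y_b|^2\mathd t+2\E\int_0^\infty\sum_bz_b\nabla m_b\cdot A\nabla y_b\,\mathd t. \]
  With $x_b=\E m_b$, Doob's weak type inequality gives $\E\sup_tm_b(t)\leqslant x_b(1-\log x_b)$. By (\ref{carleson}), the first term is thus $\lesssim1+\log N\lesssim L$.

  The integrand of the second term is
  \[ \sum_{a,b,c}k(b,c)\,(T_Am_c)\,w(b,a),\qquad w(b,a)=k(b,a)\nabla m_b\cdot A\nabla m_a. \]
  Since $k$ and $A$ have opposite symmetries, $w$ is antisymmetric. If some node contains $a$ and $b$ but not $c$, then $k(b,c)=k(a,c)$, so these triples cancel. The remaining triples with $c\neq b$ are those with $c\in J$, $b\in J'$ and $a\notin J'$ for some $J$. Write $m_J=\sum_{c\in J}m_c$ and $y^J=\sum_{a\notin J'}k(b,a)m_a$. The martingale $y^J$ does not depend on the choice of $b\in J'$, and $|y^J|\leqslant1$. The integrand therefore equals
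  \[ \sum_J\kappa(J)\,(T_Am_J)\,\nabla m_{J'}\cdot A\nabla y^J. \]
  Use the Cauchy--Schwarz inequality, (\ref{carleson}) with $h=(T_Am_J)^2$, and Doob's $L^2$ inequality. The expected integral is at most
  \[ 2\sum_J\|m_J\|_2\|m_{J'}\|_2\leqslant2\sum_J\|m_J\|_2^2\leqslant4L. \]
  This proves (\ref{cubic}).

  Let $\pi_b$ be the martingale of the indicator that $b$ is the first maximizer of $|z_b(\infty)|$. Put $\zeta_b=\sum_ak(b,a)T_A\pi_a$. Applying (\ref{cubic}) to $\pi$ and to $(m+\pi)/2$ gives $\E\sum_b\pi_b\zeta_b^2\lesssim L$ and $\E\sum_b\pi_b(z_b+\zeta_b)^2\lesssim L$. Hence $\E\max_bz_b^2\lesssim L$.
\end{proof}

The next lemma measures the cost of allowing arbitrary signs. For martingales with $|U|\leqslant F$ and $F>0$, put
\[ D(U,F)=\frac1F\Big|\nabla U-\frac UF\nabla F\Big|^2. \]
By It\^o's formula, this is the drift of $U^2/F$.

\begin{lemma}
  \label{lmfibre}Let $m_a\geqslant0$ and $q$ be bounded martingales, with $m=\sum_am_a$ and $q$ bounded below by a positive constant. Put $F=\sum_am_a\phi_a$. Let $U,V$ be martingales whose values are functions on $\Omega_0$, with $|U|\leqslant F$ and $\int_{\Omega_0}|V|\leqslant q$. Then
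  \begin{align*}
    \Big|\E\int_{\Omega_0}V\,T_AU\Big|\lesssim\sqrt L\,\bigg(&m(0)q(0)+\E\int_0^\infty\Big(q\frac{|\nabla m|^2}m+m\frac{|\nabla q|^2}q\Big)\mathd t\\
    &+N\,\E\int_0^\infty q\int_{\Omega_0}D(U,F)\,\mathd t\bigg).
  \end{align*}
\end{lemma}

\begin{proof}
  Let $\tau_0=0$. Given $\tau_i<\infty$, freeze the values
  \[ \bar m=m(\tau_i),\qquad\bar q=q(\tau_i),\qquad\eta=U(\tau_i)/F(\tau_i), \]
  and put $R=U-\eta F$. Let $\tau_{i+1}$ be the first later time at which
  \[ |m-\bar m|=\frac{\bar m}2\quad\text{or}\quad|q-\bar q|=\frac{\bar q}2\quad\text{or}\quad\int_{\Omega_0}\frac{R^2}F=\frac{\bar m}N. \]
  All processes are continuous on $[0,\infty]$, so almost surely only finitely many $\tau_i$ are finite. Denote by $\E_i$ and $\mathbb{P}_i$ conditioning at time $\tau_i$.

  The quantity to be estimated is $\E\int_0^\infty\int_{\Omega_0}A\nabla U\cdot\nabla V\,\mathd t$. On $[\tau_i,\tau_{i+1}]$ split $U=\eta F+R$. Here $|\eta|\leqslant1$, $m\leqslant\frac32\bar m$ and $\int|V|\leqslant\frac32\bar q$. Moreover
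  \[ F(b,\varsigma)=m+\tfrac12\varsigma\sum_ak(b,a)m_a. \]
  By Lemma \ref{lmkernel} and the $L^2$ bound for $T_Am$, the conditional contribution of $\eta F$ is at most
  \[ \tfrac32\bar q\;\E_i\max_{\Omega_0}|T_AF(\tau_{i+1})-T_AF(\tau_i)|\lesssim\sqrt L\,\bar m\bar q. \]
  On the same time interval, $\|R\|_{L^2(\Omega_0)}\lesssim\bar m/\sqrt N$ and $\|V\|_{L^2(\Omega_0)}\lesssim\sqrt N\bar q$. By It\^o's isometry, $R$ contributes $\lesssim\bar m\bar q$. Consequently
  \begin{equation}
    \Big|\E\int_{\Omega_0}V\,T_AU\Big|\lesssim\sqrt L\;\E\sum_{i:\,\tau_i<\infty}m(\tau_i)q(\tau_i).\label{windows}
  \end{equation}

  The process $R^2/F$ starts from zero at $\tau_i$. It differs from $U^2/F$ by a martingale, so its drift is $D(U,F)$. Markov's inequality for the three stopping conditions gives
  \[ \mathbb{P}_i(\tau_{i+1}<\infty)\leqslant\E_i\int_{\tau_i}^{\tau_{i+1}}\Big(\frac{4|\nabla m|^2}{\bar m^2}+\frac{4|\nabla q|^2}{\bar q^2}+\frac N{\bar m}\int_{\Omega_0}D(U,F)\Big)\mathd t. \]
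  Multiply by $\bar m\bar q$, and recall that $m\simeq\bar m$ and $q\simeq\bar q$ on $[\tau_i,\tau_{i+1}]$. Summing over $i$ bounds all terms of (\ref{windows}) except the first, which is $m(0)q(0)$.
\end{proof}

\begin{lemma}
  \label{lmchain}We have $\|T_A\|_{L^2_{Y_0}\to L^2_{Y_1}}\lesssim N\sqrt L$.
\end{lemma}

\begin{proof}
  By (\ref{extra}) it suffices to bound $\E\langle T_AU,V\rangle$ when $\|U\|_{Y_0}\leqslant1$ and $|V|\leqslant|g_{\ell'}|$ for a random label $\ell'$. This pairing equals $\E\langle U,T_{A^*}V\rangle$. Maximizing pointwise, we may assume that $|U|\leqslant f_\ell$ for a random label $\ell=(\sigma,a_1,\ldots,a_N)$. Consider the martingales with terminal values
  \[ F(\rho,\omega)=(\chi_{\{\rho=\sigma\}}+2^{-N})\prod_e\phi_{a_e}(\omega_e),\qquad\pi(\rho)=\chi_{\{\rho=\sigma'\}}+2^{-N}. \]
  At all times $|U|\leqslant F$ and $\int_\Omega F=\sum_\rho\pi(\rho)=2$. Also $|\log F|\lesssim N$ and $|\log\pi|\lesssim N$. It\^o's formula for $x\log x$ yields
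  \begin{equation}
    \E\int_0^\infty\!\!\int_\Omega\frac{|\nabla F|^2}F\,\mathd t\lesssim N,\qquad\E\int_0^\infty\sum_\rho\frac{|\nabla\pi(\rho)|^2}{\pi(\rho)}\,\mathd t\lesssim N,\label{entropy}
  \end{equation}
  and the inequality $0\leqslant U^2/F\leqslant F$ yields
  \begin{equation}
    \E\int_0^\infty\!\!\int_\Omega D(U,F)\,\mathd t\leqslant2.\label{budget}
  \end{equation}

  For each $\rho$, split the terminal value of $V(\rho,\cdot)$ according to the value $e$ of $e(\rho,\sigma')$. This gives $V=\sum_eV^e$. Put
  \[ q^{\rho,e}=\sum_{\rho'\neq\rho:\ e(\rho,\rho')=e}\pi(\rho'). \]
  Fix $\rho$, $e$ and all coordinates of $\omega$ other than $\omega_e$. As a function of $\omega_e$, $F$ has the form required in Lemma \ref{lmfibre}, with $m=\int F\,\mathd\omega_e$. Furthermore $\int|V^e|\,\mathd\omega_e\leqslant q^{\rho,e}$. Apply that lemma to $U$ and $V^e$, integrate in the other coordinates, and sum over $\rho$ and $e$. We show that each of the four resulting terms is $\lesssim N$.

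  Since $\sum_eq^{\rho,e}\leqslant2$, the initial terms add up to at most $4$. The terms containing $D$ add up to at most $4N$ by (\ref{budget}). For the other two we use the Cauchy--Schwarz inequality in the forms
  \[ \frac{|\nabla m|^2}m\leqslant\int\frac{|\nabla F|^2}F\,\mathd\omega_e,\qquad\sum_e\frac{|\nabla q^{\rho,e}|^2}{q^{\rho,e}}\leqslant\sum_{\rho'}\frac{|\nabla\pi(\rho')|^2}{\pi(\rho')}. \]
  The martingale $q^{\rho,e}$ does not depend on $\omega$. The integral of $m$ in the other coordinates does not depend on $e$, and its sum over $\rho$ is $2$. So these two terms are at most twice the two quantities in (\ref{entropy}).
\end{proof}

\subsection{The proof of Theorem \ref{th2}}

\begin{proof}
  We first amplify the pair $(Y_0,Y_1)$. Consider vectors $x=(x_{j,\nu})$, where $1\leqslant j\leqslant N$, $\nu\in\Sigma^{j-1}$, and each $x_{j,\nu}$ is a function on $\Omega$. Let $\lambda=(\ell_1,\ldots,\ell_N)$ be a sequence of labels with sign strings $\sigma^1,\ldots,\sigma^N$. For each $j$, let the vector $\Phi_\lambda$ have the entry $f_{\ell_j}$ at the place $(j,(\sigma^1,\ldots,\sigma^{j-1}))$, and let its other entries vanish. Define $\Gamma_\lambda$ in the same way from the $g_{\ell_j}$.

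  Build lattice norms $X_0,X_1$ from $\Phi_\lambda,\Gamma_\lambda$ just as $Y_0,Y_1$ were built from $f_\ell,g_\ell$. In $\langle\Phi_\lambda,|\Gamma_{\lambda'}|\rangle$, only the first $j$ at which the sign strings differ contributes. So (\ref{pairing}) gives
  \[ \|x\|_{X_1}\leqslant\|x\|_{X_0}. \]
  The definitions also give
  \[ \|x\|_{X_1}\leqslant\sum_j\Big(\sum_\nu\|x_{j,\nu}\|_{Y_1}^2\Big)^{1/2},\qquad\max_j\Big(\sum_\nu\|x_{j,\nu}\|_{Y_0}^2\Big)^{1/2}\leqslant\|x\|_{X_0}. \]
  By Lemma \ref{lmchain}, every admissible $A$ therefore satisfies
  \begin{equation}
    \|T_A\|_{L^2_{X_0}\to L^2_{X_1}}\lesssim N^2\sqrt L.\label{first}
  \end{equation}

  Next we find a single lattice between $X_0$ and $X_1$. Let $r=1+1/N$ and
  \[ \|x\|_Z=\Big(\sum_{j,\nu}\|x_{j,\nu}\|^2_{L^r(\Omega)}\Big)^{1/2}. \]
  Since $\|f_\ell\|_r\leqslant3/2$ and $\|g_\ell\|_{r'}\leqslant2N$, we have
  \begin{equation}
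    \|x\|_Z\lesssim N^{1/2}\|x\|_{X_0},\qquad\|x\|_{X_1}\lesssim N^{3/2}\|x\|_Z.\label{Z}
  \end{equation}
  Burkholder's inequality for differentially subordinate martingales bounds $T_A$ on scalar $L^r$ by $r'-1=N$, see \cite{BW}. Fubini's theorem and (\ref{extra}) then give $\|T_A\|_{L^2_Z\to L^2_Z}\lesssim N$. Our lattice $X$ has the norm
  \[ \|x\|_X=\inf_{x=x'+x''}\big(\|x'\|_{X_0}+\|x''\|_{X_1}+N^{1/2}\|x''\|_Z\big). \]
  It satisfies $\|x\|_{X_1}\leqslant\|x\|_X\leqslant\|x\|_{X_0}$.

  Split a simple $f\in L^2_X$ pointwise as $f'+f''$ so as to attain the infimum. By (\ref{first}) and (\ref{Z}),
  \begin{align*}
    \|T_Af'\|_{L^2_X}&\leqslant\|T_Af'\|_{L^2_{X_1}}+N^{1/2}\|T_Af'\|_{L^2_Z}\lesssim(N^2\sqrt L+N^2)\|f'\|_{L^2_{X_0}},\\
    \|T_Af''\|_{L^2_X}&\lesssim N^{3/2}\|T_Af''\|_{L^2_Z}\lesssim N^2\cdot N^{1/2}\|f''\|_{L^2_Z}.
  \end{align*}
  Hence
  \begin{equation}
    \sup_{A\text{ admissible}}\|T_A\|_{L^2_X\to L^2_X}\lesssim N^2\sqrt L.\label{small}
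  \end{equation}

  It remains to test $T$. Divide the first $N^2(L+1)$ pairs of signs into $N^2$ consecutive blocks of equal length. In block $i$, the first $L$ pairs give an outcome $a_i\in\mathcal{N}$. The product $\varepsilon\varepsilon'$ of the last pair gives a sign $\sigma_i$. Taken $N$ at a time, the blocks determine a random sequence of labels $\lambda$. The step functions $\Phi=\Phi_\lambda$ and $\Gamma=\Gamma_\lambda$ take values in the unit balls of $X$ and $X^*$.

  By (\ref{pairing}), $\langle\Phi_\lambda,\Gamma_{\lambda'}\rangle=\frac12k(a'_i,a_i)$ if $i$ is the first block with $\sigma_i\neq\sigma'_i$. The pairing vanishes if there is no such block. In other words,
  \[ \langle\Phi_\lambda,\Gamma_{\lambda'}\rangle=\frac12\sum_{i,H,b,\varsigma}\big[\chi_H\,k(b,a_i)\chi_{\{\sigma_i=\varsigma\}}\big](\lambda)\,\big[\chi_H\,\chi_{\{a_i=b\}}\chi_{\{\sigma_i=-\varsigma\}}\big](\lambda'). \]
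  Here $H$ runs over the atoms generated by $\sigma_1,\ldots,\sigma_{i-1}$, while $b\in\mathcal{N}$ and $\varsigma=\pm1$. Outside the tosses that determine $a_i$, the martingale differences of the first bracket are predictable multiples of products $\varepsilon_n\varepsilon'_n$, which $T$ annihilates. So $T$ maps this bracket to $\frac12\chi_H\,(Tk(b,\cdot))(a_i)$. Apply $T$ in $\lambda$, set $\lambda'=\lambda$ and take expectations. By (\ref{gain}),
  \begin{equation}
    \|T\|_{L^2_X\to L^2_X}\geqslant\E\langle T\Phi,\Gamma\rangle=\frac{N^2}4\sum_b\langle Tk(b,\cdot),\chi_{\{b\}}\rangle\geqslant\frac{N^2L}{16}.\label{large}
  \end{equation}

  Call the lattice $X_L^\pm$ when $T=T_\pm$. Combining (\ref{small}) with (\ref{brownian}), and (\ref{large}) with (\ref{models}), we obtain
  \[ \beta_2(X_L^-),\ \hbar_2(X_L^+)\lesssim16^L\sqrt L,\qquad\hbar_2(X_L^-),\ \beta_2(X_L^+)\gtrsim16^LL. \]
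  The reverse inequalities follow from these and Theorem \ref{th1}.
\end{proof}

\end{document}
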